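\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sm}{\setminus}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ex}{\mathbf{e}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Handle moves and mod 2 systolic freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov asked whether the product of two complementary mod 2 systoles of a Riemannian manifold is controlled by its volume. Among manifolds of bounded geometry, Freedman and Hastings found eleven-dimensional examples in which this fails by a power of the volume. Alpert, Balitskiy and Guth proved that no such failure is possible when one of the systoles has dimension one.

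We show that dimension one is the only exception. For all $2\leq k\leq n-2$, the standard $S^k\times S^{n-k}$ has metrics of bounded geometry and arbitrarily large volume $V$ in which both mod 2 systoles are at least $V/(\log V)^{3n}$. This is optimal up to the logarithmic factor, and includes the case of surfaces in $S^2\times S^2$.

The metrics are built from handle slides, Whitney tricks and handle cancellations. We apply a polylogarithmic number of these moves in reverse, so that the incidence matrix seen in a cyclic branched cover becomes an expander.
\end{abstract}

\maketitle

\section{Introduction}

Informally, a \emph{systole} of a Riemannian manifold is the size of its smallest essential cycle. We work with coefficients in $\Z/2$ and write $\sys_k(M)$ for the systole in degree $k$. Product metrics on $S^k\times S^{n-k}$ satisfy an inequality
\[
\sys_k(M)\cdot\sys_{n-k}(M)\leq C\vol(M),
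\]
and Gromov \cite{Gr} asked whether all metrics do. The failure of this inequality is called \emph{systolic freedom}. With integer coefficients freedom is widespread \cite{Gr,BK}, but it is much harder to arrange modulo $2$.

The first examples modulo $2$ are due to Freedman \cite{Fr} and Freedman--Meyer--Luo \cite{FML}, and include metrics on $S^2\times S^2$. When these are scaled to have bounded geometry and volume $V$, the inequality fails only by a fractional power of $\log V$. After the discovery of new quantum codes by Hastings--Haah--O'Donnell \cite{HHO} and Panteleev--Kalachev \cite{PK}, Freedman and Hastings \cite{FH} obtained a failure by a power of $V$, for $k=4$ and $n=11$. Their construction creates extra homology, and needs room to keep this away from the degrees that carry the code. In the other direction, Alpert, Balitskiy and Guth \cite{ABG} ruled out a power law for $k=1$. This leaves the problem of finding the pairs $(k,n)$ for which a power law occurs. The first case, and the one with the least room, is that of surfaces in $4$--manifolds. To our knowledge no power law example was known there.

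In this paper we solve the problem. Theorem \ref{thm:main} gives, whenever $2\leq k\leq n-2$, metrics of bounded geometry on the standard smooth manifold $S^k\times S^{n-k}$, with volume $V\to\infty$ and
\[
\sys_k,\ \sys_{n-k}\ \geq\ \frac{V}{(\log V)^{3n}}.
\]
Under bounded geometry every finite systole is $O(V)$, so only the logarithmic factor could be improved. We deduce that a power law occurs exactly when $2\leq k\leq n-2$ (Corollary \ref{cor:dichotomy}). We also obtain triangulations of $S^2\times S^2$ whose homological quantum codes have almost linear distance (Corollary \ref{cor:code}).

Our use of handle moves is in the spirit of the work of Lobb, Orson and Sch\"utz \cite{LOS}. They edit a framed flow category by handle slides, Whitney tricks and cancellations, none of which changes the stable homotopy type, until its $0$--dimensional moduli spaces are exactly the entries of a normal form. We run an analogous process backwards and count the moves. Beginning with a minimal presentation of $S^{k-1}\times S^{n-k}$, we create cancelling handles and cancelling pairs of intersection points. We then use handle slides to wind a branch locus between the two points of each pair. The manifold is unchanged, but in the branched cover the pairs no longer cancel, and the incidence matrix is an expander. Since we need a diffeomorphism and a metric, we perform the moves on handles, in their classical form \cite{Mi}, and no theorem of \cite{LOS} is required.

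Three further ingredients come from earlier work. Taking the mapping torus of a periodic isometry and then doing surgery is the strategy of \cite{Fr,FML}. The algebra of such a mapping torus is that of the codes in \cite{HHO,PK} (see also \cite{BE}), and our distance estimate follows \cite{PK}. Finally, we recognise the resulting manifold by Zeeman's twist spinning argument \cite{Ze}.

\subsection{Plan of the paper}
Section \ref{sec:background} fixes our conventions about systoles and bounded geometry. In Section \ref{sec:matrix} we choose the incidence matrix and prove the algebraic estimate. In Section \ref{sec:moves} we realise this matrix by handle moves, in a branched cover of controlled volume.

In Section \ref{sec:product} we form the mapping torus of the deck transformation, and show that two small surgeries turn it into $S^k\times S^{n-k}$. The systoles are estimated in Section \ref{sec:systoles}, which ends with the corollaries and a conjecture.

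\section{Systoles and bounded geometry}
\label{sec:background}

We fix integers $n\geq4$ and $2\leq k\leq n-2$. The positive constants $C$ and $c$, and those implicit in $O(\cdot)$, depend only on $n$ and may change from line to line. Chains and homology have coefficients in $\F=\Z/2$ unless we say otherwise. Our constructions depend on an integer $m\geq2$, and we put
\[
\ell=2^m,\qquad q=10^4m .
\]

\begin{definition}
A closed Riemannian manifold has \emph{bounded geometry} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$. A family of metrics indexed by $m$ is \emph{uniform} if a single rescaling gives all of them bounded geometry.
\end{definition}

Most of our metrics are uniform for the following standard reason. Suppose that each manifold in a family is assembled from a fixed finite list of compact models, using a fixed finite list of gluings, with boundedly many models meeting at any point. Choose a metric on each model and patch these together. The result is uniform, and its volume is comparable to the number of models used.

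\begin{definition}
The \emph{systole} $\sys_j(M)$ is the infimum of the volumes of Lipschitz $j$--cycles that are non-zero in $H_j(M;\F)$. A pair $(j,d)$ has \emph{power law freedom} if there are $\varepsilon>0$ and closed $d$--manifolds $M$ of bounded geometry, with $H_j(M;\F)\neq0$ and $\vol(M)\to\infty$, such that
\[
\sys_j(M)\cdot\sys_{d-j}(M)\geq\vol(M)^{1+\varepsilon}.
\]
\end{definition}

The next lemma combines the existence of good triangulations \cite{BDG} with the Federer--Fleming deformation theorem \cite{FF,Fl}.

\begin{lemma}\label{lem:FF}
A closed $n$--manifold of bounded geometry has a triangulation in which each simplex is $C$--bi-Lipschitz to a standard one and each vertex lies in at most $C$ simplices. Every Lipschitz cycle of volume $v$ is homologous to a simplicial cycle with at most $Cv$ simplices.
\end{lemma}

In particular, a homology class represented by a cycle of volume $v$ is also represented by a smooth cycle $z$ contained in a union of at most $Cv$ unit balls. We may take $z$ transverse to any finite collection of chains of complementary dimension. The intersection numbers $z\cdot\gamma\in\F$ are then linear in the chain $\gamma$, and vanish when $\gamma$ is a null-homologous cycle. The chains we construct are piecewise smooth, and we identify them with their subdivisions.

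\section{An expanding incidence matrix}
\label{sec:matrix}

In this section we construct the matrix that will record the intersections between our handles. Put $Q=\{0,\dots,q-1\}$ and $Q'=Q\sm\{0\}$. For $I=Q$ or $Q'$, let $\F[I]$ be the vector space with basis $I\times\Z/\ell$, and let $\tau$ act on it by $\tau(i,a)=(i,a+1)$. We write $|u|$ for the number of non-zero coordinates of $u$, and $\langle\, ,\rangle$ for the standard pairing.

Let $J$ be a symmetric $Q\times Q$ matrix over $\F$ with zero diagonal, and let $s_i\in\{0,\dots,\ell-1\}$ for $i\in Q$. Define $\widehat A\colon\F[Q]\to\F[Q]$ by
\begin{equation}\label{eq:A}
\widehat A(i,a)=(i,a)+\sum_{j\in Q}J_{ij}\Big((j,a)+(j,a+s_i-s_j)\Big).
\end{equation}
This map is symmetric, commutes with $\tau$, and satisfies $|\widehat Au|\leq2q|u|$. Let
\[
A\colon\F[Q']\to\F[Q]
\]
be its restriction. The transpose $A^t$ is $\widehat A$ followed by the projection to $\F[Q']$.

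\begin{theorem}\label{thm:algebra}
One can choose $J$ and the $s_i$ so that the following holds when $B\colon\F[I]\to\F[I']$ is either $A$ or $A^t$. Suppose $f\in\F[I]$ and $g\in\F[I']$ satisfy $|f|+|g|\leq\ell/(100q)$ and
\[
\langle f,(1+\tau)u\rangle=\langle g,Bu\rangle\qquad\text{for all }u\in\F[I].
\]
Then $\langle f,u\rangle=\langle g,v\rangle$ whenever $Bu=(1+\tau)v$.
\end{theorem}

If $B$ is viewed as a chain complex with two terms, the theorem says that a small cocycle in the middle degree of its mapping torus vanishes on every cycle. It is a version of the distance estimate of \cite{PK}, for a matrix designed so that the sum in \eqref{eq:A} cancels in pairs on setting $\tau=1$.

We think of $(i,a)$ as an edge of a bipartite graph, running from the left vertex $a\in\Z/\ell$ to the right vertex $a+s_i\in\Z/\ell$. The edges at any vertex are indexed by $Q$. Thus $\widehat A=1+J_L+J_R$, where $J_L$ applies $J$ at every left vertex and $J_R$ applies $J$ at every right vertex. Let $N(S,T)$ be the number of edges from a set $S$ of left vertices to a set $T$ of right vertices.

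\begin{lemma}\label{lem:random}
One can choose $J$ and the $s_i$ so that
\begin{enumerate}
\item $\max(|x|,|Jx|)\geq q/10$ for every non-zero $x\in\F^Q$;
\item $N(S,T)\leq q|S||T|/\ell+(q/40)\sqrt{|S||T|}$ for all $S$ and $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $J$ uniformly at random. For $x\neq0$, the linear map $J\mapsto Jx$ has image $x^\perp$. Indeed $\langle x,Jx\rangle=0$, and $y\in x^\perp$ is the image of $yz^t+zy^t$ for any $z$ with $\langle z,x\rangle=1$. So $Jx$ is uniformly distributed on $x^\perp$. At most $2^{0.47q}$ vectors have weight less than $q/10$. Hence (1) fails with probability at most $2^{0.94q-q+1}<1$.

As in \cite{AR}, choose the $s_i$ independently and uniformly. For a non-trivial character $\chi$ of $\Z/\ell$, Hoeffding's inequality shows that $|\sum_i\chi(s_i)|>q/40$ with probability at most $4\exp(-q/6400)$. Since $4\ell\exp(-q/6400)<1$, some choice avoids this for every $\chi$. Expanding the indicator functions of $S$ and $T$ in characters gives (2).
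\end{proof}

We fix such a choice. The next argument is of the kind introduced by Sipser and Spielman \cite{SS}.

\begin{lemma}\label{lem:expand}
If $B$ is $A$ or $A^t$, and $|u|\leq\ell/40$, then $|Bu|\geq|u|/20$.
\end{lemma}

\begin{proof}
In both cases it suffices to count the edges of non-zero index in the support of $\widehat Au$. Let $S$ and $T$ be the sets of left and right endpoints of edges in the support of $u$. Then $|S|,|T|\leq\ell/40$, so Lemma \ref{lem:random}(2) gives $N(S,T)\leq q(|S|+|T|)/40$.

At each vertex of $S$ there are at least $q/10-1$ edges of non-zero index on which $u$ or $J_Lu$ is non-zero. If such an edge does not end in $T$, then $u$ and $J_Ru$ vanish on it, so it lies in the support of $\widehat Au$. The same holds with left and right exchanged, and the two resulting sets of edges are disjoint. Therefore
\[
|Bu|\geq\Big(\frac q{10}-1\Big)(|S|+|T|)-2N(S,T)\geq\frac q{40}(|S|+|T|).
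\]
Finally, $|u|\leq q\min(|S|,|T|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
Put $\rho=\tau^{-1}=\tau^t$. The hypothesis says that $B^tg=(1+\rho)f$. Let $g_j=(1+\rho+\dots+\rho^{j-1})g$, so that
\[
B^tg_j=(1+\rho^j)f\qquad\text{and}\qquad|B^tg_j|\leq2|f| .
\]
We claim that $|g_j|\leq40|f|$ for all $j$. This holds for $g_0=0$. If it holds for $g_j$, then $|g_{j+1}|\leq40|f|+|g|\leq\ell/40$, and Lemma \ref{lem:expand} proves it for $g_{j+1}$.

Since $B^tg_\ell=0$, the same lemma gives $g_\ell=0$. This means that $g$ has even weight on each orbit of $\tau$. So $g=(1+\rho)w$ for some $w$, and we may choose $w$ to have weight at most $\ell/2$ on each orbit. Now $g_j=(1+\rho^j)w$. If $w$ has weight $h$ on an orbit, then the average over $j\in\Z/\ell$ of the weight of $g_j$ on that orbit is $2h-2h^2/\ell\geq h$. Consequently $|w|\leq40|f|$.

The vector $f+B^tw$ is killed by $1+\rho$, so it is constant on orbits. Its weight is at most $|f|+80q|f|<\ell$, so it is zero. If $Bu=(1+\tau)v$, we conclude that
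\[
\langle f,u\rangle=\langle w,Bu\rangle=\langle w,(1+\tau)v\rangle=\langle g,v\rangle.\qedhere
\]
\end{proof}

\section{Handle moves with bounded geometry}
\label{sec:moves}

In this section we realise $A$ and $A^t$ as boundary maps in a branched cover of $Y_0=S^{k-1}\times S^{n-k}$. Let $\sigma=S^{k-1}\times\{\pt\}\subset Y_0$, with its product framing. We identify $S^1$ with $\R/\Z$, and write $\ex(t)=\exp(2\pi it)\in\partial D^2$.

Suppose $\kappa\subset Y_0$ is an embedded $(n-3)$--sphere with tubular neighbourhood $\kappa\times D^2$, and $\mu\colon Y_0\sm\kappa\to S^1$ restricts to the angular coordinate on this neighbourhood. Then $\mu$ determines an $\ell$--fold cyclic cover $Y\to Y_0$ branched along $\kappa$. We denote its deck transformation by $\tau$, and write $\kappa=D_+\cup D_-$ as a union of hemispheres.

\begin{theorem}\label{thm:cover}
There are such $\kappa$ and $\mu$, with $\kappa\cap\sigma=\emptyset$ and $\mu$ constant near $\sigma$, a lift $\tilde\sigma\subset Y$ of $\sigma$, and a $\tau$--invariant metric on $Y$, with the following properties.
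\begin{enumerate}
\item The metrics are uniform, and $c\ell\leq\vol(Y)\leq C\ell m^{3n-3}$. On neighbourhoods $D_+\times D^2$ of $D_+$ and $\tilde\sigma\times D^{n-k}$ of $\tilde\sigma$, the metric is a product independent of $m$. On the first of these, $\tau$ acts by the rotation $\ex(1/\ell)$.
\item There are linear maps commuting with $\tau$,
\begin{align*}
P&\colon\F[Q']\to C_k(Y),& S&\colon\F[Q]\to C_{k-1}(Y),\\
P'&\colon\F[Q]\to C_{n-k}(Y),& S'&\colon\F[Q']\to C_{n-k-1}(Y),
\end{align*}
such that $\partial P=SA$ and $\partial P'=S'A^t$. We call the images of the basis vectors the \emph{basic chains}. A unit ball in $Y$ meets at most $Cq$ of them.
\item The chains $S(j,b)$ and $S'(i,a)$ are pairwise disjoint embedded spheres. The sphere $S(0,b)$ meets $P'(0,0)$ transversely in one point if $b=0$, and misses it otherwise.
\item The basic chains miss both neighbourhoods in \textup{(1)}, except that $P'(0,0)$ meets $\tilde\sigma\times D^{n-k}$ in one normal disc.
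\end{enumerate}
\end{theorem}

We first describe the idea. The manifold $Y_0$ bounds a ball with one $(k-1)$--handle attached. We add $q-1$ cancelling pairs of $(k-1)$-- and $k$--handles. Whenever $J_{ij}=1$, we also add two points of opposite sign to the intersection of the $i$th attaching sphere with the $j$th belt sphere. In the language of \cite{LOS}, Whitney tricks and cancellations return this presentation to its normal form. We then choose $\kappa$ to link the Whitney circle of the pair $(i,j)$ a total of $s_i-s_j$ times, so that the pair lifts to the two terms in \eqref{eq:A}. These linking numbers are exponentially large in $m$, but handle slides produce them in polynomially many steps.

\subsection{Undoing cancellations and Whitney tricks}

Regard $S^{n-1}$ as the compactification of $\R^{n-2}\times\R$, and call the last coordinate the \emph{height}. For $-2\leq p\leq q-1$, let $B_p\subset\R^{n-2}$ be the unit ball centred at $(10p,0,\dots,0)$. Fix small round discs
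\[
e\subset\R^{k-1}\times0\qquad\text{and}\qquad x\subset0\times\R^{n-k-1}
\]
about the origin of $\R^{n-2}$, of dimensions $k-1$ and $n-k-1$. In each $B_j$ with $j\in Q$ place a translate $x_j$ of $x$. If $j\neq0$, also place there a disjoint translate $e_j$ of $e$. We use the same relative positions in every ball.

A translate of $e$ meets $x_j$ exactly when the difference of their centres lies in $e\times x$. For $i\in Q'$ and $j\in Q$, let $b_{ij}$ be the following motion. Translate $e_i$ along a lane beside the row of balls until it is near $x_j$. Move it so that the difference of the centres enters $e\times x$ transversely through $\partial e\times x$, and leaves transversely through $e\times\partial x$. Then return it to its starting position. It touches no other disc on the way, and we keep $b_{ii}$ inside $B_i$.

During $b_{ij}$ the sphere $\partial e_i$ crosses $x_j$ once, the disc $e_i$ crosses $\partial x_j$ once, and the two boundaries never meet. We call this event a \emph{clasp}. At unit speed the motion takes time $O(q)$.

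Let $b$ be the concatenation, in any order, of those $b_{ij}$ with $J_{ij}=1$. Let $b'$ be the concatenation of the $b_{ii}$. We form a movie with the height as time. Below height $-2$ we play $b$. Between heights $-2$ and $2$ nothing moves. Above height $2$ we play $b$ backwards, followed by $b'$. The whole movie has length $O(q^3)$.

After rounding corners, the trace of $e_i$ is a $k$--disc $\Delta_i$ and the trace of $x_j$ is an $(n-k)$--disc $\Delta'_j$. We call these discs \emph{rods}. Two rods of the same kind are disjoint. Their boundaries
\[
E_i=\partial\Delta_i\quad(i\in Q'),\qquad X_j=\partial\Delta'_j\quad(j\in Q)
\]
form a link in $S^{n-1}$, and each component is framed by its rod.

We perform surgery on this link. The \emph{piece} glued in for $E_i$ is $\Delta_i\times S^{n-k-1}$, and the piece glued in for $X_j$ is $\Delta'_j\times S^{k-1}$. Here we use a second copy of each rod.

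\begin{proposition}\label{prop:Y0}
The result of the surgery is diffeomorphic to $Y_0$. For a fixed interior point $p_0\in\Delta'_0$, the diffeomorphism can be chosen to take $\{p_0\}\times S^{k-1}$, with its product framing, to $\sigma$.
\end{proposition}

\begin{proof}
A motion followed by its reverse is a contractible loop of motions. Contracting it gives an isotopy of the framed link that fixes the $X_j$ and removes $b$ and its reverse. This performs all the Whitney tricks at once. The link is now split into the unknot $X_0$ and the pairs $(E_i,X_i)$.

Surgery on $X_i$ gives $S^{k-1}\times S^{n-k}$, the boundary of a ball with one $(k-1)$--handle attached. The belt sphere of this handle is the rod $\Delta'_i$, capped off in the piece. The sphere $E_i$ meets it transversely in one point, so the $k$--handle attached along $E_i$ cancels the $(k-1)$--handle \cite{Mi}. Each pair therefore contributes a standard sphere to a connected sum. What remains is the surgery on $X_0$, which is $(\Delta'_0\cup\Delta'_0)\times S^{k-1}$.
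\end{proof}

From now on we identify the surgered manifold with $Y_0$. Give $S^{n-1}$ a uniform metric of volume $O(q^{3n-3})$ that is Euclidean on a ball of radius $O(q^3)$ containing the rods. Up to translation, the rods and their framings can be built from finitely many local patterns, each showing a disc at rest, moving, turning or clasping, or the end of a rod. The pieces inherit decompositions into finitely many kinds of model. So $Y_0$ has a uniform metric of volume $O(q^{3n-3})$, unchanged away from the link and equal to a fixed product near $\sigma$.

\subsection{Handle slides}

Let $\Sigma_p\subset\R^{n-2}\times\{0\}$ be the sphere of radius $2$ concentric with $B_p$, for $-2\leq p\leq q-1$. Join consecutive spheres by straight segments, and let $H$ be a thin regular neighbourhood of the union. It is disjoint from the rods, so it lies in $Y_0$. It is a boundary connected sum of $q+2$ copies of $S^{n-3}\times D^2$ arranged in a row. The spheres $\Sigma_p$, oriented alike, form a basis of $H_{n-3}(H;\Z)$.

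Consider the boundary connected sum of two copies of $S^{n-3}\times D^2$. Sliding one $(n-3)$--handle over the other gives an orientation-preserving self-diffeomorphism that acts on homology by an elementary matrix. After an isotopy, it is the identity near two prescribed discs in the boundary. We fix such a diffeomorphism for each of the four matrices
\[
\begin{pmatrix}1&\pm1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\pm1&1\end{pmatrix}.
\]
An \emph{adjacent slide} is a diffeomorphism of $H$ given by one of these on two neighbouring summands, and by the identity elsewhere.

\begin{lemma}\label{lem:slides}
There is a composite $\varphi=\varphi_1\circ\dots\circ\varphi_r$ of $r=O(m^3)$ adjacent slides such that the coefficient of $[\Sigma_i]$ in $\varphi_*[\Sigma_{-2}]$ is $s_i$ for every $i\in Q$.
\end{lemma}

\begin{proof}
Start with the vector $(1,0,\dots,0)$. Adding each of the first two coordinates to the other in turn displays all the Fibonacci numbers less than $\ell$ in $O(m)$ steps. Each $s_i$ is a sum of distinct Fibonacci numbers. When one of its summands appears, add it to the coordinate indexed by $i$. This uses $O(qm)$ elementary matrices in all.

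Three adjacent slides exchange two neighbouring coordinates up to sign. So every elementary matrix is induced by $O(q)$ adjacent slides.
\end{proof}

We define $\kappa=\varphi(\Sigma_{-2})$. In the present metric this sphere may be very complicated, so we change the metric on $H$.

\begin{proposition}\label{prop:metric}
There is a uniform metric on $Y_0$ of volume $O(m^{3n-3})$, unchanged away from $H$, in which a tubular neighbourhood of $\kappa$ is isometric to a fixed product of a round sphere and a flat disc.
\end{proposition}

\begin{proof}
First adjust the metric so that it is a product near $\partial H$, is such a fixed product near $\Sigma_{-2}$, and is the same on all the middle summands of $H$. Let $h$ be its restriction to $H$ and $h_\partial$ its restriction to $\partial H$. Put $\psi_j=\varphi_1\circ\dots\circ\varphi_j$, with $\psi_0$ the identity.

Cut $Y_0$ along $\partial H$ and insert $r$ copies of $\partial H\times[0,1]$. Counting from the outside, give the $j$th copy the metric
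\[
dy^2+(1-\chi(y))\,(\psi_{j-1})_*h_\partial+\chi(y)\,(\psi_j)_*h_\partial,
\]
where $\chi$ is a fixed cutoff equal to $0$ near $y=0$ and $1$ near $y=1$. Give the inner copy of $H$ the metric $\varphi_*h$. These metrics fit together, and inserting collars does not change the pair $(Y_0,\kappa)$.

Pulling back by $\psi_{j-1}$ identifies the $j$th collar with the one that interpolates between $h_\partial$ and $(\varphi_j)_*h_\partial$. This involves only finitely many local models and has volume $O(q)$. The inner copy of $(H,\kappa)$ is isometric to $(H,\Sigma_{-2})$. The total volume added is $O(m^4)$.
\end{proof}

\subsection{The branched cover}

Let $\mu\colon S^{n-1}\sm\kappa\to S^1$ represent the linking number with $\kappa$. Each link component has a neighbourhood that contracts in the complement of $H$, because its rod misses $H$. We may therefore take $\mu$ to be constant near each component, and extend it over the pieces by constants.

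We may also take $\mu$ to be the angular coordinate near $\kappa$. When $n=4$ this can require changing the trivialisation of the tubular neighbourhood by rotations, and we make that change over $D_-$ only.

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Pull the metric of Proposition \ref{prop:metric} back to $Y$. Over a small disc in $\kappa$, the preimage of the tubular neighbourhood is the product of that disc with the $\ell$--fold branched cover of a flat disc. Replace the singular metric on the second factor by $dt^2+\lambda(t)^2d\theta^2$. Here $\lambda(t)=t$ for $t\leq1$, after which $\lambda$ grows exponentially until it has size comparable to $\ell$, and near the boundary the metric is the pulled back one. We can arrange that the area is $O(\ell)$, and that $\lambda\geq1$ and $|\lambda'|,|\lambda''|\leq C\lambda$ for $t\geq1$. The replacement is invariant under rotations, so it is globally well defined and $\tau$--invariant. This proves (1), for any lift of $\sigma$.

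The cover of $S^{n-1}$ is trivial below height $-1$ and above height $1$. A loop that goes up through $B_i$ and down through $B_j$ has linking number $s_i-s_j$ with $\kappa$, for a suitable orientation. So we can label the sheets over both regions by $\Z/\ell$ in such a way that $\tau$ adds $1$, and going up through $B_i$ adds $s_i$. Each rod and each piece has $\ell$ disjoint lifts. We label the lifts of a rod, and of its piece, by the sheet in which the rod lies below height $-1$. Take $\tilde\sigma$ in the lifted piece of $X_0$ with label $0$.

Choose an interior point $o_j\in\Delta'_j$, with $o_0$ away from $p_0$. Let $S(j,b)$ be the sphere $\{o_j\}\times S^{k-1}$ in the lifted piece of $X_j$ with label $b$. Define $S'(i,a)$ in the same way in the lifted pieces of $E_i$.

To define $P(i,a)$, take the lift of the rod $\Delta_i$ with label $a$, and cap it off by the disc $\Delta_i\times\{\pt\}$ in its own piece. The surgeries have punctured the rod once at each of its clasps. Each puncture is bounded by a sphere $\{\pt\}\times S^{k-1}$ in a lifted piece of some $X_j$. Join this sphere to the corresponding $S(j,b)$ by a cylinder $(\text{arc})\times S^{k-1}$. We choose the arcs independently of $a$. Since $n-k\geq2$, we can keep them away from a fixed disc about $p_0$.

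A clasp in $b$ joins lifts with equal labels, and so contributes $(j,a)$. A clasp in the reverse of $b$ lies in sheet $a+s_i$, and so contributes $(j,a+s_i-s_j)$. The clasp in $b'$ contributes $(i,a)$. Comparing with \eqref{eq:A} gives $\partial P=SA$. Define $P'(j,b)$ in the same way from the rod $\Delta'_j$. The same clasps are now counted from the other side, so $\partial P'=S'A^t$.

A unit ball meets boundedly many lifted rods and pieces. Each of these contains parts of $O(q)$ basic chains, which proves (2). The chain $P'(0,0)$ meets the lifted pieces of the $X_j$ only in its cap $\Delta'_0\times\{\pt\}$, and all the basic chains lie over the complement of $H$. This gives (3) and (4).
\end{proof}

\section{The product of two spheres}
\label{sec:product}

We now add a dimension. Let
\[
T=\big(Y\times[0,1]\big)\big/\big((y,1)\sim(\tau y,0)\big)
\]
be the mapping torus of $\tau$, with the locally product metric. The formula
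\begin{equation}\label{eq:untwist}
(z,\zeta,t)\longmapsto\big(z,\ex(t/\ell)\zeta,\ex(t)\big)
\end{equation}
identifies the mapping torus of $\kappa\times D^2$ with $\kappa\times D^2\times S^1$. In particular, $D_+\times D^2\times S^1$ is a framed neighbourhood of a circle in $T$. Let $T'$ be the result of surgery on this circle. Let $M$ be the result of a further surgery on $\tilde\sigma\times\{1/2\}$, with its product framing.

\begin{theorem}\label{thm:product}
The manifold $M$ is diffeomorphic to $S^k\times S^{n-k}$. It has a uniform metric with $c\ell\leq\vol(M)\leq C\ell m^{3n-3}$, which agrees with that of $T$ outside the two surgery regions.
\end{theorem}

The main step is to show that the first surgery removes all dependence on $\kappa$ and $\ell$. This is Zeeman's theorem on twist spun knots \cite{Ze}, with $Y_0$ in place of a sphere. We give a proof in the language of Montesinos twins \cite{Mo}, since we need to follow $\tilde\sigma$. Write $Y_0^\circ$ for $Y_0$ with a small open ball, disjoint from $\sigma$, removed.

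\begin{proposition}\label{prop:spin}
There is a diffeomorphism $T'\cong\partial(Y_0^\circ\times D^2)$ taking $\tilde\sigma\times\{1/2\}$ to $\sigma\times\{\pt\}\subset Y_0^\circ\times S^1$, and respecting the product framings.
\end{proposition}

\begin{proof}
Let $Z$ be the exterior of $\kappa$ in $Y_0$. Its preimage in $Y$ is
\[
\widetilde Z=\{(y,u)\in Z\times S^1\mid\mu(y)=\ell u\},\qquad\tau(y,u)=(y,u+1/\ell).
\]
We recover $Y$ by gluing $(z,\ex(u))\in\kappa\times\partial D^2$ to $\big((z,\ex(\ell u)),u\big)\in\widetilde Z$.

The map $((y,u),t)\mapsto(y,u+t/\ell)$ identifies the mapping torus of $\widetilde Z$ with $Z\times S^1$. Together with \eqref{eq:untwist}, it presents $T$ as the union of $Z\times S^1$ and $\kappa\times D^2\times S^1$, glued by
\[
\gamma\colon\big((z,\ex(\theta)),u\big)\longmapsto\big(z,\ex(u),\ex(\ell u-\theta)\big).
\]
The first surgery replaces $\kappa\times D^2\times S^1$ by
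\[
U=(D_-\times D^2\times S^1)\cup(\partial D_+\times D^2\times D^2)\cup(D_+\times S^1\times D^2),
\]
which has the same boundary $\kappa\times S^1\times S^1$.

This expression is symmetric. It shows that $U$ is also obtained from $\kappa\times S^1\times D^2$ by surgery on the framed circle $D_-\times S^1\times D^2$. So $T'$ is obtained by one surgery from
\[
(Z\times S^1)\cup_\gamma(\kappa\times S^1\times D^2).
\]
This last manifold is $Y_0\times S^1$. A diffeomorphism is given by the identity on $Z\times S^1$, and by
\[
(z,\ex(u),\omega)\longmapsto\big((z,\ex(\ell u)\bar\omega),u\big)
\]
on the other part. The surgery circle becomes $\{\pt\}\times S^1$. Up to a constant reflection, its framing differs from the product framing by $\ell$ full rotations of a plane. Since $\ell$ is even and $n-1\geq3$, this loop of rotations is contractible in $SO(n-1)$. Surgery with the product framing gives $\partial(Y_0^\circ\times D^2)$.

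Finally, $\mu$ is constant near $\sigma$. So our identification of the mapping torus of $\widetilde Z$ with $Z\times S^1$ takes $\tilde\sigma\times\{1/2\}$ to $\sigma\times\{\pt\}$ with the product framing. The later steps do not move it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $W$ be $Y_0^\circ\times[0,1]$ with a $k$--handle attached along $\sigma\times\{1\}$. By Proposition \ref{prop:spin}, $M\cong\partial(W\times[0,1])$. Attaching the same handle to $Y_0\times[0,1]$ gives $D^k\times S^{n-k}$ with an open ball removed. To obtain $W$ we also remove a tube joining this ball to the boundary. Hence $W\cong D^k\times S^{n-k}$, and $M\cong S^k\times S^{n-k}$.

The metric on $T$ is uniform, and $\vol(T)=\vol(Y)$. By Theorem \ref{thm:cover}(1), the second surgery takes place in a fixed model. In the coordinates \eqref{eq:untwist}, the metrics on the first surgery region converge smoothly to a product as $m\to\infty$. Both surgeries can therefore be performed with uniform metrics, changing the volume by $O(1)$.
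\end{proof}

\section{Almost linear systoles and further consequences}
\label{sec:systoles}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $2\leq k\leq n-2$. The standard smooth manifold $S^k\times S^{n-k}$ has metrics of bounded geometry, with arbitrarily large volume $V$, such that
\[
\sys_k\geq\frac{V}{(\log V)^{3n}}\qquad\text{and}\qquad\sys_{n-k}\geq\frac{V}{(\log V)^{3n}}.
\]
\end{theorem}

We use the manifold $M$ of Section \ref{sec:product}. For $u\in\F[Q']$ and $v\in\F[Q]$, define chains in $T$ by
\begin{align*}
F(u)&=P(u)\times\{0\},& G(v)&=S(v)\times[0,1],\\
F'(v)&=P'(v)\times\{0\},& G'(u)&=S'(u)\times[0,1].
\end{align*}
The chains in the first row have dimension $k$, and those in the second have dimension $n-k$. By Theorem \ref{thm:cover}(4) they miss both surgery regions, so they are also chains in $M$. Write $\delta\in\F[Q]$ for the basis vector $(0,0)$, and put $\nu=1+\tau+\dots+\tau^{\ell-1}$. By \eqref{eq:A}, the vector $A^t\delta$ has even weight on each orbit of $\tau$.

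\begin{lemma}\label{lem:relations}
For all $u$ and $v$, the chains
\[
F((1+\tau)u)+G(Au)\qquad\text{and}\qquad F'((1+\tau)v)+G'(A^tv)
\]
are null-homologous cycles in $M$.
\end{lemma}

\begin{proof}
In $T$ they are the boundaries of $P(u)\times[0,1]$ and $P'(v)\times[0,1]$. The first of these misses the surgery regions, which proves the first claim.

The chain $P'(v)\times[0,1]$ meets the surgery regions in $\langle v,\delta\rangle$ normal discs of $\tilde\sigma\times\{1/2\}$. So in $M$ the second cycle is homologous to $\langle v,\delta\rangle$ times a meridian of this sphere. For $v=\nu\delta$ we have $\langle v,\delta\rangle=1$, while $(1+\tau)v=0$ and $A^tv=\nu A^t\delta=0$. It follows that the meridian is null-homologous in $M$.
\end{proof}

Choose $w_0\in\F[Q']$ with $(1+\tau)w_0=A^t\delta$, and put
\[
\alpha=G(\nu\delta),\qquad\beta=F'(\delta)+G'(w_0).
\]

\begin{lemma}\label{lem:dual}
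The chains $\alpha$ and $\beta$ are cycles, and $\alpha\cdot\beta=1$.
\end{lemma}

\begin{proof}
We have
\[
\partial\alpha=S((1+\tau)\nu\delta)\times\{0\}=0,\qquad\partial\beta=S'\big(A^t\delta+(1+\tau)w_0\big)\times\{0\}=0.
\]
The cycle $\alpha$ is the embedded copy of $S^{k-1}\times S^1$ swept out by the spheres $S(0,b)$. By Theorem \ref{thm:cover}(3), it misses $G'(w_0)$ and meets $F'(\delta)$ transversely in one point.
\end{proof}

\begin{proposition}\label{prop:small}
An $(n-k)$--cycle in $M$ of volume less than $c\ell/q^2$ has zero intersection with $\alpha$. A $k$--cycle of volume less than $c\ell/q^2$ has zero intersection with $\beta$.
\end{proposition}

\begin{proof}
Take an $(n-k)$--cycle of volume less than $c\ell/q^2$. By Lemma \ref{lem:FF}, it is homologous to a cycle $z$ in general position that lies in at most $Cc\ell/q^2$ unit balls. Define $f\in\F[Q']$ and $g\in\F[Q]$ by
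\[
\langle f,u\rangle=z\cdot F(u),\qquad\langle g,v\rangle=z\cdot G(v).
\]
By Theorem \ref{thm:cover}(2), each of these balls meets the images under $F$ and $G$ of only $O(q)$ basis vectors. So $|f|+|g|\leq\ell/(100q)$ if $c$ is small enough. Lemma \ref{lem:relations} gives $\langle f,(1+\tau)u\rangle=\langle g,Au\rangle$ for all $u$. Theorem \ref{thm:algebra}, with $B=A$ and the pair $(u,v)=(0,\nu\delta)$, now shows that $z\cdot\alpha=0$.

For a $k$--cycle $z$ we argue in the same way with $F'$, $G'$ and $B=A^t$. Applying Theorem \ref{thm:algebra} to the equation $A^t\delta=(1+\tau)w_0$ gives $z\cdot F'(\delta)=z\cdot G'(w_0)$. This says that $z\cdot\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:product}, $M\cong S^k\times S^{n-k}$. If $n\neq2k$, then $H_k(M)$ and $H_{n-k}(M)$ are one-dimensional, and Lemma \ref{lem:dual} shows that $\alpha$ and $\beta$ generate them. If $n=2k$, then the intersection form on the two-dimensional space $H_k(M)$ is alternating, so $\alpha\cdot\beta=1$ implies that $\alpha$ and $\beta$ form a basis. In either case, Poincar\'e duality and Proposition \ref{prop:small} give
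\[
\sys_k(M),\ \sys_{n-k}(M)\ \geq\ c\ell/m^2 .
\]

Rescale by a constant so that the metrics have bounded geometry. This affects only the constants. The volume satisfies $c\ell\leq V\leq C\ell m^{3n-3}$, so $V\to\infty$ and $\log V\geq cm$ for large $m$. Hence $V/(\log V)^{3n}\leq C\ell/m^3$, which is less than both systoles once $m$ is large.
\end{proof}

Alpert, Balitskiy and Guth \cite{ABG} proved that a closed $d$--manifold of bounded geometry with $H_1(M;\F)\neq0$ satisfies
\[
\sys_1(M)\cdot\sys_{d-1}(M)\leq C(d,\varepsilon)\vol(M)^{1+\varepsilon}
\]
for every $\varepsilon>0$. Together with Theorem \ref{thm:main}, this gives the complete answer.

\begin{corollary}\label{cor:dichotomy}
Let $0<j<d$. The pair $(j,d)$ has power law freedom if and only if $2\leq j\leq d-2$.
\end{corollary}

The case $n=4$ has a combinatorial form.

\begin{corollary}\label{cor:code}
There are triangulations of $S^2\times S^2$ with uniformly bounded vertex degrees and $N\to\infty$ triangles, in which every homologically non-trivial mod $2$ cycle or cocycle of degree two involves at least $cN/(\log N)^{12}$ triangles.
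\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:FF} to the metrics of Theorem \ref{thm:main}, so that $N$ is comparable to $V$. A simplicial cycle has area at most $C$ times its number of triangles. The same bound holds for the cycle of dual cells that is Poincar\'e dual to a simplicial cocycle.
\end{proof}

In other words, the toric code with qubits on the triangles of a standard $S^2\times S^2$ can have checks of bounded weight and almost linear distance.

We have not tried to optimise the exponent $3n$. The logarithmic loss cannot be removed by adjusting our parameters, since Lemma \ref{lem:random}(2) forces $q$ to grow with $\ell$. We expect that this is a feature of cyclic covers rather than of dimension four.

\begin{conjecture}
There are a constant $c>0$ and metrics of bounded geometry on $S^2\times S^2$, with arbitrarily large volume $V$, such that $\sys_2\geq cV$.
\end{conjecture}

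\end{document}
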